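\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs}

\title{The motivic Segal conjecture for finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
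\newcommand{\bM}{\mathbb{M}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\Abar}{\bar{\mathscr{A}}}
\newcommand{\EG}{\mathbf{E}G}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\longto}{\longrightarrow}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove the motivic Segal conjecture, in its equivariant form, for all
finite diagonalizable $\ell$-groups over Noetherian schemes of finite
dimension.  For a finite group~$G$ of order invertible in a field~$k$, we
show that the conjecture holds if and only if, for each prime~$\ell$, the
Sylow $\ell$-subgroups of~$G$ become diagonalizable over $k(\mu_\ell)$.
In particular, the motivic analogue of Carlsson's theorem fails for every
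nonabelian $\ell$-group, even over~$\bC$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a finite group, and let $I(G)$ be the augmentation ideal of its
Burnside ring~$A(G)$.  Segal's conjecture identifies the dual of the
classifying space of~$G$ with the $I(G)$-adic completion of the fixed points
of the equivariant sphere spectrum.  It was proved for groups of prime order
by Lin~\cite{Lin80} and Gunawardena~\cite{Gun81}, for elementary abelian
groups by Adams--Gunawardena--Miller~\cite{AGM85}, and in general by
Carlsson~\cite{Car84}.

To state the motivic analogue, let $S$ be a separated Noetherian scheme of
finite dimension.  Let $G$ be a finite group scheme over~$S$ that is either
diagonalizable, or constant of order invertible on~$S$.  Let $\bS_G$ be the
unit of the equivariant stable motivic category $SH^G(S)$ of~\cite{Hoy17},
and let $\EG$ be the geometric universal $G$-space, with quotient~$BG$.
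Collapsing $\EG$ to a point gives a map $\gamma_G$, with fixed point
map~$\Gamma_G$:
$$
\gamma_G \colon \bS_G \longto F(\EG_+, \bS_G) \,, \qquad
\Gamma_G \colon (\bS_G)^G \longto F(BG_+, \bS) \,.
$$
The motivic Segal conjecture asks whether these are equivalences after a
completion, which now also involves the Hopf map $\eta \in \pi_{1,1}(\bS)$.

Gregersen and Rognes~\cite{GR23} proved a non-equivariant form of this
for $G = \mu_\ell$, with $\ell$ a prime.  They constructed a map $e \colon
\bS \to \Sigma L_{-\infty}^\infty$ to a limit of Thom spectra over
$B\mu_\ell$.  They showed that its $(\ell,\eta)$-completion is a
$\pi_{*,*}$-isomorphism when $S$ is essentially smooth over a field or
Dedekind domain containing $1/\ell$, and an equivalence over such a field.
In this paper we treat all finite diagonalizable $\ell$-groups, and we
decide the conjecture for all finite groups over all fields in which their
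order is invertible.

\begin{theorem} \label{thm:A}
Let $S$ be a separated Noetherian scheme of finite dimension, let $\ell$ be
any prime, and let $G = \mu_{\ell^{a_1}} \times \dots \times
\mu_{\ell^{a_r}}$.  Then $\gamma_G$ is an equivalence in $SH^G(S)$ after
$(\ell,\eta)$-adic completion.  In particular,
$((\bS_G)^G)^\wedge_{\ell,\eta} \simeq F(BG_+, \bS^\wedge_{\ell,\eta})$
in $SH(S)$.
\end{theorem}

\begin{theorem} \label{thm:B}
Let $k$ be a field and $G$ a finite group of order invertible in~$k$.
The following are equivalent.
\begin{enumerate}
\item[(a)] $\gamma_G$ is an equivalence in $SH^G(k)$ after
$(I(G),\eta)$-adic completion.
\item[(b)] $\Gamma_G$ is an equivalence in $SH(k)$ after
$(I(G),\eta)$-adic completion.
\item[(c)] For each prime $\ell$ dividing $|G|$, the Sylow $\ell$-subgroups
of~$G$ are abelian, and $\mu_{\ell^a} \subset k(\mu_\ell)$, where $\ell^a$
is their exponent.
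\end{enumerate}
When they hold there is an equivalence
$$
\Bigl( \bigvee_{(N)} \Sigma^\infty BW_G(N)_+ \Bigr)^\wedge_{I(G),\eta}
	\simeq F(BG_+, \bS^\wedge_\eta) \,,
$$
where $N$ runs over the conjugacy classes of subgroups and $W_G(N)$ is the
Weyl group.
\end{theorem}

Thus the conjecture holds for $S_3$, $A_4$ and~$A_5$ over every field in
which the order is invertible.  It holds for $C_4$ precisely when
$\sqrt{-1} \in k$, and it never holds for $D_8$, $Q_8$ or~$S_4$.

We also sharpen the theorem of Gregersen and Rognes in its original
formulation.  Their map is an equivalence after completion over every base
as above, and its target needs no completion.

\begin{theorem} \label{thm:C}
Let $S$ be a separated Noetherian scheme of finite dimension and $\ell$ any
prime.  The map~$e$ induces an equivalence $\bS^\wedge_{\ell,\eta} \simeq
\Sigma L_{-\infty}^\infty$ in $SH(S)$.
\end{theorem}

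Two recent preprints enter, and only through the generality of the base.
We use Bachmann--Hopkins~\cite{BH26} when $\ell$ is not invertible on~$S$,
and Bachmann--Elmanto--Morrow~\cite{BEM25} when $S$ is not essentially
smooth over a field or Dedekind domain.  Neither is needed for
Theorem~\ref{thm:B}, or for Theorems~\ref{thm:A} and~\ref{thm:C} over the
bases allowed in~\cite{GR23}.  In related work,
Allen--Piessevaux~\cite{AP25} study cellular equivariant motivic spectra for
finite abelian groups over~$\bC$.  We do not use their results.

In Section~\ref{sec:coh} we recall what we need about motivic cohomology.
In Section~\ref{sec:Singer} we iterate the motivic Singer construction
of~\cite{GR23} to obtain an analogue of the $\Ext$-calculation
of~\cite{AGM85}.  The descent from unipotent invariants used there follows
Priddy--Wilkerson~\cite{PW85}.  Section~\ref{sec:towers} contains a
comparison theorem for towers, which takes the place of the delayed limit
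Adams spectral sequence of~\cite{GR23}.  In Sections~\ref{sec:equiv}
and~\ref{sec:diag} we prove Theorem~\ref{thm:A}.  The induction is modeled
on that of Carlsson and of Caruso--May--Priddy~\cite{CMP87}.  We identify
the boundary map in it by a calculation in coherent cohomology.

The induction works because the gerbes that it meets are neutral.  For other
groups one meets non-trivial Brauer classes, and we show that these are
obstructions.  In Section~\ref{sec:SB} we prove that a symbol which dies on
a Severi--Brauer scheme also dies on its \v{C}ech object, with coefficients
in a suitable \emph{finite} cell spectrum.  In Section~\ref{sec:constant} we
transfer such a symbol to a nonzero class in the kernel of~$\Gamma_G$ with
these coefficients, and prove Theorem~\ref{thm:B}.  Section~\ref{sec:Lin}
contains the proof of Theorem~\ref{thm:C}.

\section{Motivic cohomology modulo its coefficients}
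\label{sec:coh}

Let $S$ be separated and Noetherian of dimension $d < \infty$.  We work with
stable $\infty$-categories, omit $\Sigma^\infty$, and write $D = F(-,\bS)$.
A finite cell spectrum is a finite extension of spheres $S^{t,w}$.  The
\emph{Chow degree} of the bidegree $(t,w)$ is $t-2w$.  Let $SH(S)_{\ge n}$
be generated under colimits and extensions by the $\Sigma^{t,w} U_+$ with
$U$ smooth and $t-w \ge n$.  A spectrum is \emph{bounded below} if it lies
in one of these subcategories.

Let $\bM = \bS/\ell \wedge \bS/\eta$.  A map is an
\emph{$(\ell,\eta)$-equivalence} if its smash product with~$\bM$ is an
equivalence or, what is the same, if its $(\ell,\eta)$-completion is one.
We use the same language for other finitely generated ideals.

Let $H = H\bZ/\ell$ be Spitzweck's motivic cohomology
spectrum~\cite{Spi18}, which is stable under base change, and let $H^{p,q} =
\pi_{-p,-q} H$.  We use the following results.

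\begin{enumerate}
\item[(H1)] If $E \in SH(S)_{\ge n}$, then $\pi_{t,w} E = 0$ for
$t-w < n-d$ \cite[\S3]{SS18}.
\item[(H2)] $MGL$ is a filtered colimit of finite cell spectra with cells
of Chow degree~$0$, the cofiber of $\bS/\eta \to MGL$ lies in
$SH(S)_{\ge2}$, and $MGL/(\ell, a_1, a_2, \dots) \simeq H$.  Here the $a_i
\in \pi_{2i,i} MGL$ are generators of the Lazard ring \cite{Hoy15, Spi18}.
In particular, $H$ is cellular and lies in $SH(S)_{\ge0}$.
\item[(H3)] If $S$ is connected then $H^{0,0} = \bF_\ell$, and $H^{p,q} = 0$
if $q<0$, or if $q=0$ and $p<0$.  See~\cite{Spi18} for $S$ essentially
smooth over a field or Dedekind domain.  In general $H\bZ$ is the zeroth
slice of~$\bS$, with weight zero part $R\Gamma_{\mathrm{cdh}}(-,\bZ)$, by
the main theorems of~\cite{BEM25}.
\item[(H4)] $H \wedge H$ is the free $H$-module on the monomials $\tau^E
\xi^R$.  The Hopf algebroid $\sA_{*,*} = \pi_{*,*}(H \wedge H)$, and the
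action of its dual~$\sA$ on $H^{*,*}(B\mu_\ell) = H^{*,*}[v]\{1,u\}$, are
given by Voevodsky's formulas \cite{Voe03, HKO17, Spi18}, which are recalled
in~\cite[\S\S2, 5]{GR23}.
\end{enumerate}

The references for the last equivalence in~(H2) and for the freeness in~(H4)
assume that $\ell$ is invertible.  Both statements are proved over all
schemes in~\cite{BH26}; see \S1.2 there.  The formulas in~(H4) then extend
from $\bZ[1/\ell]$ to~$\bZ$, and so to all~$S$, because
$H^{*,*}(\Spec\bZ)$ injects into $H^{*,*}(\Spec\bZ[1/\ell])$ by the
localization sequence.

Suppose that $S$ is connected, and order the pairs $\alpha = (q,p)$
lexicographically.  Let $J_{\ge\alpha}$ and $J_{>\alpha}$ be the
corresponding sums of groups $H^{p,q}$, and let $J = J_{>(0,0)}$.  By~(H3)
these are ideals, $H^{*,*}/J = \bF_\ell$, and $J \cdot J_{\ge\alpha} \subset
J_{>\alpha}$.  Each monomial $\tau^E \xi^R \ne 1$ has positive degree and
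non-negative weight, so
\begin{equation} \label{eq:invariant}
\eta_R(x) \equiv \eta_L(x) \mod J_{>\alpha} \sA_{*,*}
	\qquad\text{for $x \in J_{\ge\alpha}$.}
\end{equation}

\begin{definition}
Let $\Abar$ be the dual of the bigraded Hopf algebra
$$
\sA_{*,*}/J\sA_{*,*} = \bF_\ell[\xi_1, \xi_2, \dots] \otimes
	\Lambda(\tau_0, \tau_1, \dots) \,.
$$
A homomorphism of $\Abar$-modules is an \emph{$\Ext$-equivalence} if it
induces an isomorphism on $\Ext_{\Abar}(-, \bF_\ell)$ or, equivalently, on
$\Tor^{\Abar}(\bF_\ell, -)$.
\end{definition}

The algebra $\Abar$ does not depend on~$S$.  It is generated by $\beta$ and
the~$P^i$.  For all~$\ell$, including $\ell=2$, its Cartan formula says that
$\beta$ is a derivation and that $P = \sum_i P^i$ is multiplicative.

\section{Iterated Singer constructions}
\label{sec:Singer}

For $r\ge1$ let
$$
R = \bF_\ell[v_1, \dots, v_r] \otimes \Lambda(u_1, \dots, u_r)
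	= H^{*,*}(B\mu_\ell^r)/J \,.
$$
Here $u_i$ and $v_i$ have bidegrees $(1,1)$ and $(2,1)$, with $\beta u_i =
v_i$, $P u_i = u_i$ and $P v_i = v_i + v_i^\ell$.  Let $\omega$ be the
product of all nonzero linear forms in the~$v_i$.  The Cartan formula
extends the $\Abar$-action uniquely to $R_{\loc} = R[1/\omega]$.

For an $\Abar$-module~$M$ let $T(M) = \bF_\ell[v^{\pm1}] \otimes \Lambda(u)
\otimes M$, with
\begin{equation} \label{eq:Singer}
\begin{aligned}
\beta(f \otimes m) &= \beta f \otimes m \,, \\
P(f \otimes m) &= \sum_{j\ge0} P(f) \, z^{(\ell-1)j}
	\bigl( 1 \otimes P^j m + z u v^{-1} \otimes \beta P^j m \bigr) \,,
\end{aligned}
\end{equation}
where $z = v^{\ell-1}/(1+v^{\ell-1})$ is expanded as a power series in~$v$.

\begin{proposition}[Gregersen--Rognes] \label{prop:GR}
$T(M)$ is an $\Abar$-module, and there is an $\Ext$-equivalence $T(M) \to
\Sigma^{-1,0} M$.
\end{proposition}

\begin{proof}
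Take $S = \Spec\bC$.  Then $H^{*,*} = \bF_\ell[\tau]$, the class $\tau$ is a
central non-zero-divisor in~$\sA$, and $\Abar = \sA/\tau$.  View $M$ as an
$\sA$-module.  Summing the formulas of \cite[Lem.~6.7, Prop.~6.8]{GR23} over
all operations gives~\eqref{eq:Singer}, so $\Sigma^{1,0} T(M)$ is the large
Singer construction $R_\mu(M)$.  By \cite[Thm.~7.4]{GR23}, the evaluation
$R_\mu(M) \to M$ induces an isomorphism on $\Ext_{\sA}(-, H^{*,*})$, for
every $\sA$-module~$M$.  On modules killed by~$\tau$, change of rings
identifies $\Ext^{s+1}_{\sA}(-, H^{*,*})$ with $\Ext^s_{\Abar}(-,
\bF_\ell)$, up to a shift in weight.
\end{proof}

Let $U \subset GL_r(\bF_\ell)$ be the group of substitutions $v_i \mapsto
v_i + \sum_{j<i} a_{ij} v_j$, acting in the same way on the~$u_i$.  Its
order is $\nu = \ell^{r(r-1)/2}$.

\begin{lemma} \label{lem:invariants}
There is an $\Abar$-module isomorphism $R_{\loc}^U \cong T^r(\bF_\ell)$.
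\end{lemma}

\begin{proof}
This is clear for $r=1$.  In general write $U = E \rtimes U'$, where $E$
consists of the substitutions $v_i \mapsto v_i + a_i v_1$ for $i\ge2$.  Put
$$
y_i = v_i - v_i^\ell/v_1^{\ell-1} \qquad\text{and}\qquad
s_i = u_i - u_1 v_i/v_1 \qquad (i \ge 2) \,.
$$
These are $E$-invariant.  The classes $u_1, s_2, \dots, s_r$ are exterior
generators of $R_{\loc}$, and the $E$-invariants in $\bF_\ell[v_1^{\pm1},
v_2, \dots, v_r]$ are $\bF_\ell[v_1^{\pm1}, y_2, \dots, y_r]$.  Up to a unit
in the latter ring, $\omega$ is the product of the nonzero linear forms in
the~$y_i$.

Let $R'$ be the analogue of~$R$ on generators $u'_i, v'_i$ for $2 \le i \le
r$.  Sending $u, v, u'_i, v'_i$ to $u_1, v_1, s_i, y_i$ thus defines a
$U'$-equivariant ring isomorphism $T(R'_{\loc}) \cong R_{\loc}^E$.  On
$T(R'_{\loc})$ the formulas~\eqref{eq:Singer} define a derivation~$\beta$
and a multiplicative operation~$P$.  It therefore suffices to check
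$\Abar$-linearity on generators.  Direct calculation, with $v = v_1$ in the
definition of~$z$, gives
$$
\beta s_i = \beta y_i = 0 \,, \qquad
P y_i = y_i + z^{\ell-1} y_i^\ell \,, \qquad
P s_i = s_i + z u_1 v_1^{-1} y_i \,,
$$
in agreement with~\eqref{eq:Singer}.  Now take $U'$-invariants and use
induction.
\end{proof}

\begin{theorem} \label{thm:AGM}
Every surjective $\Abar$-module homomorphism $R_{\loc} \to \Sigma^{-r,0}
\bF_\ell^{\,\nu}$ is an $\Ext$-equivalence.
\end{theorem}

\begin{proof}
Order the Laurent monomials in the $v_i$ lexicographically, with $v_1 > v_2
> \dots > v_r$.  Embed $\bF_\ell[v_1, \dots, v_r][1/\omega]$ in the field of
formal series such that each nonempty subset of the support has a largest
element.  Let $\res \colon R_{\loc} \to \Sigma^{-r,0} \bF_\ell$ take the
coefficient of $u_1 \cdots u_r/(v_1 \cdots v_r)$.

The operations $\beta$ and $P^i$ act termwise on such series with
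coefficients in $\Lambda(u_1, \dots, u_r)$, and satisfy the Cartan formula.
Hence they extend the operations on $R_{\loc}$.  On Laurent monomials $\res$
is the $r$-th tensor power of the residue for $r=1$, which is $\Abar$-linear
\cite[Lem.~6.2]{GR23}.  Thus $\res$ is $\Abar$-linear.  The $U$-invariant
element
$$
u_1 \cdots u_r \prod_{i=1}^r \Bigl( \frac{1}{v_i}
	\prod_{0 \ne a \in \langle v_1, \dots, v_{i-1} \rangle}
	\frac{a}{v_i + a} \Bigr)
$$
has leading term $u_1 \cdots u_r/(v_1 \cdots v_r)$, so $\res$ is nonzero on
$R_{\loc}^U$.  By Proposition~\ref{prop:GR} and
Lemma~\ref{lem:invariants}, $\Hom_{\Abar}(R_{\loc}^U, \bF_\ell)$ is
one-dimensional and spanned by an $\Ext$-equivalence.  So the restriction of
$\res$ to $R_{\loc}^U$ is an $\Ext$-equivalence.

Define an $\Abar[U]$-linear map
$$
\phi \colon R_{\loc} \longto \Map(U, \Sigma^{-r,0} \bF_\ell) \,, \qquad
	\phi(x)(g) = \res(gx) \,.
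$$
For each $g \ne 1$ in~$U$ some $gv_i - v_i$ is a unit, so $U$ acts freely on
the spectrum of $\bF_\ell[v_1, \dots, v_r][1/\omega]$.  This ring therefore
contains an element of degree~$0$ and trace~$1$, and $R_{\loc}$ is
projective over $\bF_\ell[U]$.  So is the target of~$\phi$.

For the mapping cone $C$ of~$\phi$, the derived $U$-coinvariants thus agree
with the invariants~$C^U$.  We have shown that $\bF_\ell \otimes^L_{\Abar}
C^U = 0$.  Hence the bounded below complex $\bF_\ell \otimes^L_{\Abar} C$
has trivial derived $U$-coinvariants.  Since $U$ is an $\ell$-group, a
lowest nonzero homology group would have nonzero coinvariants.  So the
complex is acyclic, and $\phi$ is an $\Ext$-equivalence.

In particular $\phi$ identifies its target, of dimension~$\nu$, with
$\bF_\ell \otimes_{\Abar} R_{\loc}$.  A surjection as in the statement is
therefore $\phi$ followed by an isomorphism.
\end{proof}

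\section{Towers of Adams resolutions}
\label{sec:towers}

The following convergence result is due to Mantovani~\cite{Man}.  We include
a proof in the generality that we need.

\begin{lemma} \label{lem:convergence}
If $Y \in SH(S)$ is bounded below, then
$$
Y^\wedge_{\ell,\eta} \simeq \Tot(H^{\wedge \bullet+1} \wedge Y)
\qquad\text{and}\qquad
Y^\wedge_\eta \simeq \Tot(MGL^{\wedge \bullet+1} \wedge Y) \,.
$$
\end{lemma}

\begin{proof}
Let $H' = \fib(\bS \to H)$.  The first totalization is
$(\ell,\eta)$-complete, so we must show that $\lim_s H'^{\wedge s} \wedge
\bM \wedge Y = 0$.  By~(H2), the map $(\ell,\eta) \colon A = S^{0,0} \vee
S^{1,1} \to \bS$ lifts to a map $A \to H'$ with cofiber in $SH(S)_{\ge1}$.
Choose $k$ so that $A^{\wedge k} \wedge \bM \to \bM$ is null, and let $Q \in
SH(S)_{\ge1}$ be the cofiber of $A^{\wedge k} \to H'^{\wedge k}$.  Then
$H'^{\wedge k} \wedge \bM \to \bM$ factors through $Q \wedge \bM$.  By
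iteration, $H'^{\wedge ki} \wedge \bM \to \bM$ factors through $Q^{\wedge i}
\wedge \bM$.  By~(H1), each homotopy group of the tower is pro-zero, over
each smooth $S$-scheme.  The proof for $MGL$ is the same, with $A = S^{1,1}$
and with $\bS/\eta$ in place of~$\bM$.
\end{proof}

\begin{definition}
Let $S$ be connected.  A tower $\{Y_n\}_n$ of bounded below spectra is
\emph{admissible} if each $H \wedge Y_n$ is a free $H$-module with only
finitely many generators below any given weight, and the Chow degrees of all
these generators have a lower bound independent of~$n$.  We write
$\bar H^{*,*}(Y_n) = H^{*,*}(Y_n)/J$ and $\bar H_{*,*}(Y_n) =
H_{*,*}(Y_n)/J$.
\end{definition}

\begin{proposition} \label{prop:comparison}
Let $\{Y'_n\} \to \{Y_n\}$ be a map of admissible towers such that
$$
\colim_n \bar H^{*,*}(Y_n) \longto \colim_n \bar H^{*,*}(Y'_n)
$$
is an $\Ext$-equivalence.  Then $\lim_n Y'_n \to \lim_n Y_n$ is an
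$(\ell,\eta)$-equivalence in $SH(S)$.
\end{proposition}

\begin{proof}
Pullback to a connected smooth affine $S$-scheme preserves limits and the
hypotheses.  It therefore suffices to show that the completed map is a
$\pi_{*,*}$-isomorphism.

Let $C^s(Y) = \pi_{*,*}(H^{\wedge s+1} \wedge Y)$ be the cobar complex.  For
$Y$ in either tower it is a free left $H^{*,*}$-module on generators of Chow
degree $\ge -c$, with $c$ independent of $Y$ and~$s$.  The quotient $\bar
C^*(Y) = C^*(Y)/J$ is finite in each tridegree, and is dual to the bar
complex computing $\Tor^{\Abar}(\bF_\ell, \bar H^{*,*}(Y))$.  Since $\Tor$
commutes with filtered colimits, the map $\{\bar C^*(Y'_n)\} \to \{\bar
C^*(Y_n)\}$ induces a pro-isomorphism on cohomology in each tridegree.

By~\eqref{eq:invariant} the $J_{\ge\alpha} C^*(Y)$ are subcomplexes, and for
$\alpha = (q,p)$ there is an isomorphism of complexes
$$
J_{\ge\alpha} C^*(Y) / J_{>\alpha} C^*(Y) \cong H^{p,q} \otimes \bar C^*(Y) \,.
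$$
In internal bidegree $(t,w)$ this can be nonzero only if $2q - p \le t - 2w
+ c$.  By (H1) and~(H3) we also need $q \ge 0$ and $p \le q+d$.  These
inequalities have finitely many solutions, and do not involve~$n$.  By the
five lemma, $\{C^*(Y'_n)\} \to \{C^*(Y_n)\}$ induces a pro-isomorphism on
cohomology in each tridegree.

Fix $w$, and let $X_n^\bullet$ be the cosimplicial spectrum of maps from
$S^{0,w}$ to $H^{\wedge\bullet+1} \wedge Y_n$.  Define $X_n'^\bullet$
likewise, and put $\Theta(X) = \lim_n \Tot X_n^\bullet$.  The totalization
of the Postnikov layer $\tau_{[t,t]} X_n^\bullet$ has $\pi_{t-s}$ equal to
$H^s(C^*(Y_n))_{t,w}$.  Hence $\Theta(\tau_{[a,b]} X') \to
\Theta(\tau_{[a,b]} X)$ is an equivalence for $a=b$, then for all finite $a
\le b$, and by passage to the limit for $b = \infty$.  Finally,
$\Theta(\tau_{<a} X)$ and $\Theta(\tau_{<a} X')$ have no homotopy in degrees
$\ge a$.  Letting $a \to -\infty$ gives $\Theta(X') \simeq \Theta(X)$.  Now
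apply Lemma~\ref{lem:convergence}.
\end{proof}

\section{Equivariant motivic spectra}
\label{sec:equiv}

Our assertions are Zariski local on~$S$, which we take to be affine.  We
recall the following from Hoyois~\cite{Hoy17} and Khan--Ravi~\cite{KR}.  The
category $SH^G(S)$ is obtained from pointed motivic $G$-spaces by
universally inverting the representation spheres $T^W = W/(W \setminus 0)$.
It is compactly generated by the $T^{-W} \wedge U_+$, with $U$ a smooth
affine $G$-scheme, and homotopy purity holds in it.  The category $SH^G(U)$
depends only on the stack $[U/G]$.  For a smooth representable map~$q$ of
such stacks, $q^*$ has a left adjoint $q_\sharp$ that satisfies base change
and the projection formula.

It follows that $q^*$ preserves limits and function objects, and that the
fixed point functor $(-)^G$ commutes with smooth base change.  The latter
preserves colimits, so $(X \wedge E)^G \simeq X^G \wedge E$ for cellular $E
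\in SH(S)$.  If $G$ acts freely on~$U$, and $\xi$ is a virtual
representation, then
\begin{equation} \label{eq:free}
F(T^\xi \wedge U_+, E)^G \simeq F(Th(\xi \downarrow U/G), E)
	\qquad\text{for $E \in SH(S)$.}
\end{equation}
The map $\EG_+ \to \bS_G$ is characterized by two properties.  Its source
lies in the localizing ideal generated by the $U_+$ with $U$ smooth and
free, and it becomes an equivalence after smashing with any such~$U_+$.

Let $a_W \colon \bS_G \to T^W$ be the zero section, with fiber $(W \setminus
0)_+$, and let $T^{\infty W} = \colim_m T^{mW}$.  An equivariant map $U \to
W \setminus 0$ gives a nullhomotopy of $a_W \wedge U_+$.  By
Mayer--Vietoris, $T^{\infty W} \wedge U_+ = 0$ whenever such maps exist on
an invariant open cover of~$U$.  In particular $T^{\infty W}$ is an
idempotent algebra, whose modules are the objects on which $a_W$ is
invertible.  The vanishing also holds when $U$ is free and $W \ne 0$, since
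$W$ then descends to a vector bundle on~$U/G$.  Hence
\begin{equation} \label{eq:EG}
\EG_+ \simeq \bigwedge_i \fib(\bS_G \to T^{\infty W_i})
\end{equation}
for any finite list of nonzero representations such that $G$ acts freely on
$\prod_i (W_i \setminus 0)$.

For the rest of this section $G = \prod_{i=1}^r \mu_{n_i}$ is
diagonalizable, with coordinate characters $\chi_1, \dots, \chi_r$.  For a
subgroup $N \subset G$, let $W_N$ be the sum of the characters of~$G$ that
are non-trivial on~$N$, and let $\tE_N = T^{\infty W_N}$.  Then $\tE_1 =
\bS_G$ and $\tE_N \wedge \tE_{N'} \simeq \tE_{NN'}$.  The next lemma is the
diagonalizable counterpart of the geometric fixed point theory of
Gepner--Heller~\cite{GH}.

\begin{lemma} \label{lem:geometric}
The functor $X \mapsto \tE_N \wedge X$ is a symmetric monoidal equivalence
from $SH^{G/N}(S)$ to the $\tE_N$-modules in $SH^G(S)$.  Its inverse takes
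$\tE_N \wedge T^W$ to $T^{W^N}$.
\end{lemma}

\begin{proof}
Since $N$ is linearly reductive, $U \mapsto U^N$ preserves smoothness and
torsors under vector bundles.  It also preserves finite products and
Nisnevich squares, and takes $T^W$ to $T^{W^N}$.  So it induces a symmetric
monoidal colimit-preserving functor $\Phi^N \colon SH^G(S) \to SH^{G/N}(S)$.
This is left inverse to inflation, and takes $\tE_N$ to the unit.  By the
universal property of $SH^G(S)$, it remains to show that the monoidal
transformation $\tE_N \wedge U^N_+ \to \tE_N \wedge U_+$ is an equivalence
for smooth affine~$U$.

The ideal of $U^N$ is generated by homogeneous functions whose weights are
non-trivial on~$N$.  Thus $U \setminus U^N$ locally admits equivariant maps
to $W_N \setminus 0$, and $\tE_N \wedge (U \setminus U^N)_+ = 0$.  The same
holds for the complement of the zero section in the normal bundle of~$U^N$.
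By purity, both $\tE_N \wedge U_+$ and $\tE_N \wedge U^N_+$ map by
equivalences, compatibly, to the smash product of $\tE_N$ with the Thom
space of that bundle.
\end{proof}

\begin{lemma} \label{lem:neutral}
Let $\chi$ be a character of~$G$ with kernel~$N$.  There is an isomorphism
of stacks $[(\chi \setminus 0)/G] \cong [\bG_{m,S}/N]$, with $N$ acting
trivially, under which $\gamma_G$ pulls back to $\gamma_N$ over the base
$\bG_{m,S}$.
\end{lemma}

\begin{proof}
Let $n$ be the order of $\chi$ in the character group~$\hat G$.  The $n$-th
power map makes $[(\chi \setminus 0)/G]$ a gerbe over $\bG_m$, banded
by~$N$.  Since $\Ext(\hat G, \bZ) \to \Ext(\langle\chi\rangle, \bZ)$ is
onto, the extension $\bZ \to \frac1n\bZ \to \langle\chi\rangle$ is the
restriction of an extension $\bZ \to \Lambda \to \hat G$.  Then $\Spec
\bZ[\Lambda] \to \bG_m$ is a $G$-torsor with an equivariant map to $\chi
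\setminus 0$.  This is a section of the gerbe, and gives the isomorphism.
The line bundles associated with this torsor are trivial, so each character
of~$G$ pulls back to its restriction to~$N$.  Now use~\eqref{eq:EG} with
$W_i = \chi_i$.
\end{proof}

\begin{lemma} \label{lem:bounded}
For each virtual sum of characters~$\xi$, the spectrum $(T^\xi \wedge
\EG_+)^G$ is cellular and bounded below.
\end{lemma}

\begin{proof}
Let $\chi = \bigoplus_i \chi_i$ and $U_m = \prod_i (m\chi_i \setminus 0)$,
so that $\EG_+ = \colim_m U_{m+}$.  Since $U_{m+} = \bigwedge_i
\fib(a_{m\chi_i})$, it is dualizable, with
\begin{equation} \label{eq:dual}
D(U_{m+}) \simeq \Sigma^r T^{-m\chi} \wedge U_{m+} \,.
\end{equation}
By~\eqref{eq:free}, $(T^\xi \wedge U_{m+})^G \simeq \Sigma^{-r}
D\,Th(-\xi-m\chi \downarrow U_m/G)$.  The scheme $U_m/G$ is a product of $r$
complements of zero sections in line bundles over $\bP^{m-1}$.  This Thom
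spectrum is therefore a finite cell spectrum, whose cells satisfy $t-w \le
-\dim\xi - mr + r(m-1)$.  So $(T^\xi \wedge U_{m+})^G$ has cells with $t-w
\ge \dim\xi$.  Pass to the colimit over~$m$.
\end{proof}

\section{The Segal conjecture for diagonalizable groups}
\label{sec:diag}

Let $G \ne 1$ be a finite diagonalizable $\ell$-group, and let $S$ be
connected.  Let $V = W_G$ be the sum of all non-trivial characters, and
consider the tower
$$
Y_n = (T^{-nV} \wedge \EG_+)^G \,, \qquad
	\lim_n Y_n = F(\tE_G, \EG_+)^G \,.
$$
Let $\sL$ be the set of subgroups of order~$\ell$.  For $I \subset \sL$ let
$N_I$ be the subgroup generated by the members of~$I$.  The action on
$\prod_{L \in \sL} (W_L \setminus 0)$ is free.  By~\eqref{eq:EG}, $\EG_+$ is
the total fiber of the cube $I \mapsto \tE_{N_I}$.

On the upward closed set of those $I$ with $N_I = G$, this cube is constant
at~$\tE_G$.  Let $Z \in SH(S)$ be the total fiber of the cube that is
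constant at~$\bS$ on this set and is zero elsewhere.  We obtain a map of
cubes, and hence adjoint maps
$$
\delta \colon \tE_G \wedge Z \longto \EG_+
\qquad\text{and}\qquad
\delta' \colon Z \longto \lim_n Y_n \,.
$$

\begin{proposition} \label{prop:delta}
The map $\delta'$ is an $(\ell,\eta)$-equivalence.
\end{proposition}

Let $b = F(\EG_+, H)$.  The map $H \to b$ becomes an equivalence after
smashing with~$\EG_+$, so
\begin{equation} \label{eq:HY}
H \wedge Y_n \simeq (T^{-nV} \wedge \EG_+ \wedge b)^G \,.
\end{equation}
By~\eqref{eq:free} and the Thom isomorphism, $\pi_{*,*}(T^{\xi} \wedge b)^G$
is free of rank one over $H^{*,*}(BG)$, and $a_W$ acts by the Euler class
of~$W$.

\begin{proof}[Proof of Proposition~\ref{prop:delta} when $\ell$ does not
annihilate~$G$]
Here no $N_I$ equals~$G$, so $Z = 0$.  Some non-trivial character is an
$\ell$-th power, so the mod~$\ell$ Euler class of~$V$ vanishes.  Hence the
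$b$-module map $a_V \colon b \to T^V \wedge b$ is null.  By~\eqref{eq:HY},
so is $H \wedge Y_{n+1} \to H \wedge Y_n$.  Lemmas~\ref{lem:convergence}
and~\ref{lem:bounded} now give $\lim_n (Y_n)^\wedge_{\ell,\eta} \simeq \Tot
\lim_n (H^{\wedge\bullet+1} \wedge Y_n) = 0$.
\end{proof}

Now let $G = \mu_\ell^r$.  Let $\Delta$ be the simplex with vertex
set~$\sL$, and $\Delta'$ the subcomplex of those $I$ with $N_I \ne G$.  Then
$Z \simeq \Sigma^{-1} D(\Delta/\Delta')$.  The map $I \mapsto N_I$ is a
homotopy equivalence from $\Delta'$ to the poset of proper non-trivial
subgroups of~$G$, because the $I$ with $N_I$ contained in a given such
subgroup form a simplex.  By the Solomon--Tits theorem~\cite{Sol69}, this
poset is a wedge of $\nu$ spheres of dimension $r-2$, and is empty for
$r=1$.  Hence
\begin{equation} \label{eq:Z}
Z \simeq \bigvee^{\nu} S^{-r,0} \,.
\end{equation}

Euler classes identify the characters of~$G$ with the linear forms in $v_1,
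\dots, v_r$.  The Euler class of~$V$ is~$\omega$, and we write $\omega_N$
for that of~$W_N$.  Subgroups $N$ correspond to $\bF_\ell$-rational linear
subspaces $\bP(N)$ of $\bP = \Proj \bF_\ell[v_1, \dots, v_r]$.  The open set
$O_N = \{\omega_N \ne 0\}$ is the complement of the rational hyperplanes
that do not contain~$\bP(N)$.

The $O_L$ with $L \in \sL$ cover~$\bP$.  Indeed, if $\bP(N)$ is the smallest
rational subspace containing a given point, then that point lies in $O_L$
for each $L \subset N$.  Equivalently, the $\omega_L$ generate an ideal with
radical $\fm = (v_1, \dots, v_r)$.  The next lemma is an instance of the
local cohomology method of Greenlees~\cite{Gre93}.

\begin{lemma} \label{lem:homology}
The tower $\{Y_n\}$ is admissible, and $\colim_n \bar H^{*,*}(Y_n) \cong
R_{\loc}$ as $\Abar$-modules.
\end{lemma}

\begin{proof}
The ring $H^{*,*}(BG)$ is free over $\bF_\ell[v_1, \dots, v_r]$.  Mapping to
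$T^{-nV} \wedge \tE_G \wedge b \simeq \tE_G \wedge b$ therefore identifies
$$
\pi_{-*,-*}(T^{-nV} \wedge \tE_N \wedge b)^G
	= \omega^n H^{*,*}(BG)[1/\omega_N] \subset H^{*,*}(BG)[1/\omega] \,,
$$
compatibly with the Steenrod operations on~$b$.  By~\eqref{eq:HY}, the
spectral sequence of the cube converges to $H_{*,*}(Y_n)$.  Its $E_1$-term
is the augmented \v{C}ech complex of $\omega^n H^{*,*}(BG)$ for the
elements~$\omega_L$.  So its $E_2$-term is local cohomology at~$\fm$, which
is concentrated in degree~$r$.

It follows that $H_{*,*}(Y_n)$ is free over $H^{*,*}$, on the classes
$$
\omega^n u_{i_1} \cdots u_{i_j} v_1^{-k_1} \cdots v_r^{-k_r}
	\qquad (i_1 < \dots < i_j, \ k_1, \dots, k_r \ge 1)
$$
placed in \v{C}ech degree~$r$.  Such a class has Chow degree $j-r$.  With
Lemma~\ref{lem:bounded} this proves admissibility.  Modulo~$J$ we obtain
$\bar H_{*,*}(Y_n) \cong H^r_\fm(\omega^n R)$, with the same shift,
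compatibly with the action of~$\Abar$.

The $\Abar$-action on local cohomology does not depend on the chosen
\v{C}ech complex, as one sees by taking the union of two lists of elements.
Using $v_1, \dots, v_r$, we see that the coefficient of $u_1 \cdots u_r/(v_1
\cdots v_r)$ is an $\Abar$-linear form on $H^r_\fm(R)$.  By the Cartan
formula, the perfect pairing
$$
\omega^{-n} R \otimes H^r_\fm(\omega^n R) \longto H^r_\fm(R) \longto \bF_\ell
$$
is $\Abar$-linear.  So is the Kronecker pairing of $\bar H^{*,*}(Y_n)$ with
$\bar H_{*,*}(Y_n)$.  Thus $\bar H^{*,*}(Y_n) \cong \omega^{-n} R$, and the
maps in the tower induce the inclusions.
\end{proof}

\begin{lemma} \label{lem:injective}
For $n\ge1$ the homomorphism $\bar H_{*,*}(Z) \to \bar H_{*,*}(Y_n)$ is
injective.
\end{lemma}

\begin{proof}
By naturality of the spectral sequence of a cube, the homomorphism is
induced by the inclusion of complexes
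$$
\bigoplus_{N_I = G} \bF_\ell \longto \bigoplus_I \omega^n R[1/\omega_{N_I}] \,.
$$
This lands in the direct summand spanned by the elements of degree zero that
involve no~$u_i$.  Let $j \colon O_G \to \bP$ be the inclusion, and let
$\mathscr{I} \subset \sO_\bP$ be the ideal sheaf generated by~$\omega^n$.
The map to that summand is the map of \v{C}ech complexes, for the affine
cover $\{O_L\}$, induced by the map of Zariski sheaves $j_! \bF_\ell \to
\mathscr{I}$.

For a set $A$ of rational hyperplanes let $\bP_A$ be their intersection,
with $\bP_\emptyset = \bP$.  Consider the complexes of sheaves on~$\bP$ with
terms
$$
\sF^k = \bigoplus_{|A|=k} (\bF_\ell)_{\bP_A}
\qquad\text{and}\qquad
\mathscr{G}^k = \bigoplus_{|A|=k} \sO_{\bP_A} \,.
$$
Each $\bP_A$ is empty or a projective space over~$\bF_\ell$.  Hence
$\sF^\bullet$ is a flasque resolution of $j_!\bF_\ell$, and $\sF^\bullet \to
\mathscr{G}^\bullet$ induces an isomorphism on hypercohomology.  The
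composite $j_! \bF_\ell \to \mathscr{G}^\bullet$ factors
through~$\mathscr{I}$.  So $H^*(\bP, j_!\bF_\ell) \to H^*(\bP, \mathscr{I})$
is injective.

It remains to see that our cover computes $H^*(\bP, j_!\bF_\ell)$.  For $N
\ne 1$, the set $\bP_A \cap O_N$ is nonempty precisely when all members
of~$A$ contain~$\bP(N)$.  Thus $\sF^\bullet(O_N)$ is the augmented cochain
complex of the simplex on the hyperplanes containing~$\bP(N)$.  It has no
cohomology in positive degrees, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:delta} for $G = \mu_\ell^r$]
View $Z$ as a constant tower.  By~\eqref{eq:Z} and
Lemmas~\ref{lem:homology} and~\ref{lem:injective}, $\delta'$ induces a
surjection $R_{\loc} \to \Sigma^{-r,0} \bF_\ell^{\,\nu}$.  Apply
Theorem~\ref{thm:AGM} and Proposition~\ref{prop:comparison}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We argue by induction on the order of~$G$, for all~$S$ at once.  The trivial
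group is clear, so let $G \ne 1$.  Let $C$ be the fiber of $\gamma_G \wedge
\bM$.  Since $\tE_G \wedge \EG_+ = 0$, we have
\begin{equation} \label{eq:FC}
F(\tE_G, C) \simeq F(\tE_G, \bM) \,.
\end{equation}
For each non-trivial character~$\chi$, Lemma~\ref{lem:neutral} and the
inductive hypothesis show that $C$ pulls back to zero on $\chi \setminus 0$.
So $C \wedge (\chi \setminus 0)_+ = 0$, and $a_\chi$ is invertible on~$C$.
Therefore $C$ is an $\tE_G$-module, and $C \simeq F(\tE_G, C)$.

Put $\Psi(X) = F(\tE_G, X \wedge \bM)^G$.  By~\eqref{eq:FC} and
Lemma~\ref{lem:geometric} for $N=G$, it suffices to prove that $\Psi(\bS_G)
= 0$.  The same lemma gives $\Psi(\tE_G) \simeq \bM$, and
$$
\Psi(\tE_N) \simeq F(\tE_{G/N}, \bM)^{G/N}
	\qquad\text{for $1 \ne N \ne G$.}
$$
The right hand side vanishes, by the inductive hypothesis and~\eqref{eq:FC}
for~$G/N$.

Now apply $\Psi$ to the map of cubes that defines~$\delta$.  The cofiber is
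a cube with $\Psi(\bS_G)$ at the initial vertex and zero elsewhere.  So
$\Psi(\bS_G)$ is the cofiber of $\Psi(\delta) = \delta' \wedge \bM$.  This
vanishes by Proposition~\ref{prop:delta}.
\end{proof}

\section{Severi--Brauer schemes and finite cell spectra}
\label{sec:SB}

Let $k$ be a field containing a primitive $\ell$-th root of unity~$\zeta$.
Let $\tau \in H^{0,1}$ and $\rho \in H^{1,1}$ be the classes of~$\zeta$.
(For odd~$\ell$ this use of~$\rho$ differs from that in~\cite{GR23}.)  By
the norm residue theorem~\cite{Voe11}, $\sK = H/\tau$ is the zeroth
truncation of~$H$ in the homotopy $t$-structure.  It is thus an $H$-algebra,
and
$$
\sK^{p,q}(U) = H^{p-q}(U, \underline{K}^M_q/\ell)
	\qquad\text{for $U$ smooth.}
$$
We also use Morel's isomorphism $\pi_{-q,-q}(\bS) \cong K^{MW}_q(k)$
\cite{Mor12}.  A unit $a$ on~$U$ defines a class $[a] \colon U_+ \to
S^{1,1}$, which maps to the symbol $\{a\}$ in $\sK^{1,1}(U)$.

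\begin{theorem} \label{thm:SB}
Suppose that $k$ is a finite field or a number field.  Let $P \to B$ be a
Severi--Brauer scheme over a smooth connected $k$-scheme.  Let $c \colon B_+
\to S^{q,q}$ be a stable map whose image in $K^M_q(k(P))/\ell$ is zero.
Then there is a finite cell spectrum~$K$, on which $\ell$ and~$\eta$ act
nilpotently, and a factorization
$$
\bS \longto K \longto \sK/\rho^2
$$
of the unit map, with the following property.  If $U$ is a sequential
colimit of smooth $B$-schemes over each of which $P$ is the projectivization
of a vector bundle, then $c$ maps to zero in $[U_+, \Sigma^{q,q} K]$.
\end{theorem}

The proof occupies this section.  It uses the \v{C}ech object of a splitting
variety, as in Voevodsky's work~\cite{Voe11}.  It also uses the principle,
familiar over~$\bC$ from Gheorghe--Wang--Xu~\cite{GWX21}, that killing
$\tau$ bounds the Chow degrees of homotopy groups from above.

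In $SH(B)$, let $\widetilde P$ be the cofiber of $P_+ \to \bS$, let $C_n =
\fib(\bS \to \widetilde P^{\wedge n})$, and let $C = \colim_n C_n$.  For $U$
as in the theorem, $P$ has sections Zariski locally on each term of~$U$.
Hence $U_+ \wedge \colim_n \widetilde P^{\wedge n} = 0$, and $U_+ \to \bS$
lifts to~$C$.  From now on we push these objects forward to $SH(k)$, by the
left adjoint of pullback.  Then $C_1 = P_+$, and
\begin{equation} \label{eq:lift}
\text{$U_+ \to B_+$ factors through $C \to B_+$.}
\end{equation}

The cofiber of $C_n \to C_{n+1}$ is the pushforward of $P_+ \wedge
\widetilde P^{\wedge n}$.  The projection $P \times_B P \to P$ is a Zariski
locally trivial bundle with fiber some~$\bP^m$.  Where it is trivial,
$\widetilde P$ pulls back to $\Sigma \bP^m$, whose cells have Chow
degree~$1$.  Stratify $P$ by smooth subschemes on which this bundle and the
normal bundle are trivial.  By purity,
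\begin{equation} \label{eq:cells}
\text{$C_{n+1}/C_n$ is a finite extension of spectra $\Sigma^{2i+n,i} Z_+$,}
\end{equation}
with $i\ge0$ and $Z$ smooth of dimension at most $\dim P$.

\begin{definition}
A spectrum $E \in SH(k)$ has \emph{level $\le h$} if $[\Sigma^{t,w} Z_+, E]
= 0$ whenever $t-2w > h$ and $Z$ is smooth of dimension at most $\dim P$.
Let $\mathscr{E}$ be the thick subcategory of those $E$ for which $DC \wedge
E \to F(C, E)$ is a $\pi_{*,*}$-isomorphism.
\end{definition}

\begin{lemma} \label{lem:colimits}
$\mathscr{E}$ contains the finite cell spectra.  For each~$h$, it is closed
under filtered colimits of objects of level $\le h$.
\end{lemma}

\begin{proof}
The first claim is clear.  If $E$ has level $\le h$, then
by~\eqref{eq:cells} the restriction $[\Sigma^{t,w} C, E] \to [\Sigma^{t,w}
C_n, E]$ is bijective for $n > h - (t-2w) + 1$.  Since $C_n$ is compact,
$[\Sigma^{t,w} C, -]$ commutes with the colimits in question.
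\end{proof}

\begin{lemma} \label{lem:Aprime}
There is a finite cell spectrum $A'$ such that $H \wedge A'$ has finite
level and $\sK \wedge A'$ has $\Sigma\sK/\rho$ as a retract.
\end{lemma}

\begin{proof}
First, $\sK/\rho$ has finite level.  By the Gersten resolution,
$[\Sigma^{t,w} Z_+, \sK]$ is computed from the groups $K^M_j(F)/\ell$ with
$|j - (t-2w)| \le 1$, for residue fields $F$ of~$Z$.  It is enough to know
that $\rho \colon K^M_j(F)/\ell \to K^M_{j+1}(F)/\ell$ is bijective for $j >
\dim P + 2$.  If $\ell$ is odd or $\sqrt{-1} \in F$, then $F$ has
$\ell$-cohomological dimension at most $\dim P + 2$, and both groups vanish.
The remaining case follows from the long exact sequence in Galois cohomology
for $F(\sqrt{-1})/F$.

The element $\ell_\epsilon = \sum_{i=0}^{\ell-1} \langle (-1)^i \rangle$ of
$\pi_{0,0}(\bS)$ has rank~$\ell$, and $\ell_\epsilon [\zeta] = [\zeta^\ell]
= 0$ by \cite[Lem.~3.14]{Mor12}.  So $[\zeta]$ lifts to a map $S^{0,-1} \to
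\bS/\ell_\epsilon$.  Let $A$ be its cofiber.  Since $\tau$ is the class with
integral Bockstein~$\zeta$, the $H$-module $H \wedge A$ is, up to signs, the
cofiber of
$$
(\tau, \rho) \colon \Sigma^{0,-1} H \longto H \vee \Sigma H \,.
$$

Let $A'$ be the cofiber of the coevaluation $\bS \to A \wedge DA$.  After
inverting either $\tau$ or~$\rho$, the module $H \wedge A$ is free of rank
one, and $H \wedge A'$ vanishes.  By compactness, $\tau$ and~$\rho$ act
nilpotently on $H \wedge A'$.  So it is a retract of $H/(\tau^i, \rho^i)
\wedge A'$ for some~$i$.  This is a finite extension of suspensions of
$\sK/\rho$, and hence has finite level.

Finally, $\sK \wedge A \simeq \sK \vee \Sigma\sK/\rho$ as $\sK$-modules.
The coevaluation projects by the identity to the summand $\sK$ of $\sK
\wedge A \wedge DA$.  Its cofiber is thus the sum of the other three
summands, one of which is $\Sigma\sK/\rho$.
\end{proof}

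\begin{proposition} \label{prop:E}
$\sK/\rho^2$ lies in $\mathscr{E}$.
\end{proposition}

\begin{proof}
Let $K' = \bM \wedge A'$ and $E_n = MGL/(a_1, \dots, a_n) \wedge K'$ for
$n\ge0$.  By~(H2), $\colim_n E_n \simeq H \wedge A'/\eta$.  This is $H
\wedge A' \vee \Sigma^{2,1} H \wedge A'$, and has level $\le h$ for
some~$h$.

We claim that each $E_n$ has level $\le h$.  Fix $Z$ and $j > h$, and put
$\pi(w,n) = [\Sigma^{2w+j,w} Z_+, E_n]$.  By~(H1) this vanishes for $w \ll
0$, uniformly in~$n$.  Suppose that $w$ is minimal such that $\pi(w,n) \ne
0$ for some~$n$.  For each~$m$, the kernel of $\pi(w,m) \to \pi(w,m+1)$ is a
quotient of $\pi(w-m-1,m) = 0$.  So $\pi(w,n)$ injects into the colimit
over~$m$, which is zero.  This contradiction proves the claim.

In particular $MGL \wedge K'$ has level $\le h$.  By~(H2) so does each
$MGL^{\wedge s+1} \wedge K'$, and by Lemma~\ref{lem:convergence} so does the
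$\eta$-complete spectrum~$K'$.  By~(H2) again, $MGL \wedge K'$ is a filtered
colimit of finite cell spectra of level $\le h$.  Lemma~\ref{lem:colimits}
shows that it lies in~$\mathscr{E}$.

It follows that each $E_n$ lies in~$\mathscr{E}$, and then by
Lemma~\ref{lem:colimits} that $\colim_n E_n$ does.  By thickness and
Lemma~\ref{lem:Aprime}, so do $H \wedge A'$, $\sK \wedge A'$, $\sK/\rho$
and~$\sK/\rho^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SB}]
By~\eqref{eq:cells}, $C/C_1$ lies in $SH(k)_{\ge1}$.  So $\sK^{q,q}(C)$
injects into $\sK^{q,q}(P) \subset K^M_q(k(P))/\ell$, and $c$ maps to zero
in $\sK^{q,q}(C)$.  By Proposition~\ref{prop:E}, it maps to zero in
$\pi_{-q,-q}(DC \wedge \sK/\rho^2)$.

The cellular spectrum $\sK/\rho^2$ is a filtered colimit of finite cell
spectra under~$\bS$.  For one of these, say~$K_0$, the image of $c$ in
$\pi_{-q,-q}(DC \wedge K_0) = [C, \Sigma^{q,q} K_0]$ is already zero.  Put
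$K = K_0 \wedge \bM$.  The map to the $H$-module $\sK/\rho^2$ extends
over~$K$, since the unit of~$H$ extends over~$\bM$.  Now
use~\eqref{eq:lift}.
\end{proof}

\section{The Segal conjecture for constant groups}
\label{sec:constant}

Let $G$ be a finite group of order invertible in a field~$k$.  Finite
\'etale maps are ambidextrous in $SH^G$ \cite{Hoy17}.  So finite $G$-sets
are dualizable, and their Euler characteristics define a ring homomorphism
$A(G) \to \pi_{0,0}((\bS_G)^G)$.  Completions at $I(G)$ refer to this.

We use two results of Gepner--Heller~\cite{GH}.  For $N$ normal in~$G$ there
is a symmetric monoidal functor $\Phi^N \colon SH^G(k) \to SH^{G/N}(k)$,
which preserves colimits and extends $X \mapsto X^N$.  For pointed motivic
$G$-spaces~$X$ there is a natural equivalence
\begin{equation} \label{eq:tomDieck}
\bigvee_{(N)} (\mathbf{E}W_G(N)_+ \wedge X^N)/W_G(N)
	\overset{\simeq}\longto (\Sigma^\infty X)^G \,.
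\end{equation}

A constant $\ell$-group is diagonalizable over~$k$ precisely when it is
abelian, of exponent $\ell^a$ with $\mu_{\ell^a} \subset k$.

\begin{theorem} \label{thm:failure}
Suppose that $\mu_\ell \subset k$, and that a Sylow $\ell$-subgroup $\Pi$
of~$G$ is not diagonalizable over~$k$.  Then the $(I(G),\ell,\eta)$-adic
completion of $\Gamma_G$ is not a $\pi_{*,*}$-isomorphism.
\end{theorem}

\begin{proof}
\emph{Step 1: a Brauer class.}  Let $\widetilde Q$ be a non-diagonalizable
quotient of~$\Pi$ of minimal order, and choose a central extension
\begin{equation} \label{eq:extension}
1 \to \bZ/\ell \longto \widetilde Q \longto Q \to 1 \,.
\end{equation}
Then $Q = \prod_{i=1}^r \bZ/n_i$, with all $n_i > 1$, is diagonalizable.
Choose primitive $n_i$-th roots of unity $\zeta_i \in k$.  They generate a
subfield $k_0$, which is finite or a number field.  It contains $\mu_\ell$,
since $Q \ne 1$.

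Over $k_0$, identify $Q$ with $\prod_i \mu_{n_i} \subset \bT = \bG_m^r$.
Let $B = \bT/Q \cong \bG_m^r$, with coordinates $t_1, \dots, t_r$.  Let $V$
be the representation of $\widetilde Q$ induced from a faithful character
of~$\bZ/\ell$, and let
$$
P = (\bT \times \bP(V))/Q \longto B \,.
$$
This is a Severi--Brauer scheme.  Its generic Brauer class~$\alpha$ is the
obstruction to lifting the generic fiber of the $Q$-torsor $\bT \to B$
to~$\widetilde Q$.  We view $\alpha$ in $K^M_2(k_0(B))/\ell$ by the norm
residue isomorphism.  It vanishes over $k_0(P)$.

The group $H^2(Q, \bZ/\ell)$ has a basis consisting of the products $x_i
x_j$ for $i<j$, where $x_i$ is the $i$-th coordinate modulo~$\ell$, and the
classes $y_i$ of the extensions $\bZ/\ell n_i \to \bZ/n_i$.  Our torsor
pulls $x_i$ back to~$\{t_i\}$.  The class $y_i$ differs from that of the
Kummer extension $\mu_{\ell n_i} \to \mu_{n_i}$, for which lifting is
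unobstructed, by the product of $x_i$ with the Kummer character
of~$\zeta_i$.  So $y_i$ pulls back to $\{\zeta_i, t_i\}$.  These
identifications hold up to units in~$\bF_\ell$.  Thus
$$
\alpha = \sum_{i<j} c_{ij} \{t_i, t_j\} + \sum_i b_i \{\zeta_i, t_i\} \,,
$$
where, up to units, the $c_{ij}$ and $b_i$ are the coordinates
of~\eqref{eq:extension}.

If $\widetilde Q$ is nonabelian, choose $i<j$ with $c_{ij} \ne 0$, and let
$I$ be the complement of $\{i,j\}$ in $\{1, \dots, r\}$.  If $\widetilde Q$
is abelian, then all $c_{ij}$ vanish, and a lift of the $i$-th generator
of~$Q$ has order $n_i$ unless $b_i \ne 0$.  As $\widetilde Q$ is not
diagonalizable, there is then an $i$ with $b_i \ne 0$ and $\zeta_i \notin
(k^\times)^\ell$.  In this case let $I$ be the complement of~$\{i\}$.

Lift the symbols to the sphere spectrum.  This gives a map $c \colon B_+ \to
S^{q,q}$ over~$k_0$ that represents $\alpha \cdot \prod_{m \in I} \{t_m\}$,
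where $q = r$ or $q = r+1$.  Choose $\bS \to K \to \sK/\rho^2$ as in
Theorem~\ref{thm:SB}, and from now on pull everything back to~$k$.

The $K^M_*(k)/\ell$-module $\sK^{*,*}(B)$ is free on the products of
distinct $\{t_m\}$, and $\{t_m, t_m\} = \{-1, t_m\}$.  By the choice of~$I$,
the coefficient of $\{t_1, \dots, t_r\}$ in the image of~$c$ is
\begin{equation} \label{eq:kappa}
\kappa = \pm c_{ij} \in K^M_0(k)/\ell \qquad\text{or}\qquad
\kappa = \pm b_i \{\zeta_i\} \in K^M_1(k)/\ell \,.
\end{equation}
In both cases $\kappa \ne 0$.  Having degree less than~$2$, it remains
nonzero in $\pi_{*,*}(\sK/\rho^2)$.

\emph{Step 2: a class in the kernel.}  Let $\Pi$ act on $\bT$ through~$Q$,
and let $X = G \times_\Pi \bT$.  The coordinate characters are trivial
over~$\bT$, so \eqref{eq:dual} with $m=1$ gives a $Q$-equivalence $\bT_+
\simeq \Sigma^{r,r} D(\bT_+)$.  By ambidexterity $X_+$ is dualizable, with
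$X_+ \simeq \Sigma^{r,r} D(X_+)$ in $SH^G(k)$.  Using the $G$-invariant map
$X \to B$, define
$$
\tr \colon \Sigma^{r,r} D(B_+) \longto \Sigma^{r,r} D(X_+)^G
	\simeq (\Sigma^\infty X_+)^G \longto (\bS_G)^G \,.
$$
Let $x \in \pi_{*,*}((\bS_G)^G \wedge K)$ be the image of~$\tr(c)$.

Let $U = (\EG \times X)/G = (\EG \times \bT)/\Pi$.  By naturality of $E \to
F(\EG_+, E)$ and by~\eqref{eq:free}, the composite $\Gamma_G \circ \tr$
factors through the pullback map $\Sigma^{r,r} D(B_+) \to \Sigma^{r,r}
D(U_+)$.  The ind-scheme $U$ is defined over~$k_0$, and over it $P$ is the
projectivization of the vector bundle associated with~$V$.
Theorem~\ref{thm:SB} gives $\Gamma_G(x) = 0$.

\emph{Step 3: the class is nonzero.}  Let $N$ be the kernel of $\Pi \to Q$,
and let $W = W_G(N)$.  Restriction to the normalizer of~$N$, followed
by~$\Phi^N$, gives a natural map $E^G \to (\Phi^N E)^W$.
Using~\eqref{eq:tomDieck} for~$W$, form the composite
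$$
\lambda \colon (\bS_G)^G \longto (\bS_W)^W \longto BW_+ \longto \bS \,.
$$
The scheme $X^N = W \times_Q \bT$ is a $W$-torsor over~$B$.  Since $\Phi^N$
preserves duals, the composite $D(B_+) \to D(X_+)^G \to D(X^N_+)^W$ is
pullback along this torsor.  It is an equivalence by~\eqref{eq:free}.
Moreover, \eqref{eq:tomDieck} identifies $(\Sigma^\infty X^N_+)^W$
with~$B_+$.  By naturality of~\eqref{eq:tomDieck} for $X^N_+ \to S^0$, the
map $\lambda \circ \tr$ is an equivalence $\Sigma^{r,r} D(B_+) \simeq B_+$
followed by the projection $B_+ \to \bS$.  This projection has a section.

Hence $\lambda \circ \tr$ induces a surjective $K^M_*(k)/\ell$-linear map
$\sK^{*,*}(B) \to K^M_*(k)/\ell$ that lowers degrees by~$r$.  It must kill
the products of fewer than $r$ symbols $\{t_m\}$, and so it takes $\{t_1,
\dots, t_r\}$ to a unit.  The image of $\lambda(x)$ in
$\pi_{*,*}(\sK/\rho^2)$ is therefore a unit times the class $\kappa$
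of~\eqref{eq:kappa}.  Thus $x \ne 0$.

\emph{Step 4: completion.}  Choose $i$ such that $\ell^i$ annihilates~$K$.
In the finite ring $A(G)/\ell^i$, all high powers of $I(G)$ are generated by
one idempotent~$\varepsilon$.  The class $x$ comes from the homotopy of
$(X_+ \wedge K)^G \simeq (\bT_+ \wedge K)^\Pi$, on which $A(G)$ acts through
$A(\Pi)/\ell^i$.  Since $\Pi$ is an $\ell$-group, $I(\Pi)$ is nilpotent in
that ring.  So $\varepsilon x = 0$.

Let $F$ be the fiber of~$\Gamma_G$.  By Step~2, $x$ lifts to $\pi_{*,*}(F
\wedge K)$.  Since $x = (1-\varepsilon)x$ is nonzero, the summand
$(1-\varepsilon)(F \wedge K)$ has nonzero homotopy groups.  This summand is
$F^\wedge_{I(G),\ell,\eta} \wedge K$, and $K$ is a finite cell spectrum.
Hence $\pi_{*,*}(F^\wedge_{I(G),\ell,\eta}) \ne 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Taking fixed points shows that (a) implies~(b).  If (b) holds over~$k$, then
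it holds over $k(\mu_\ell)$ by smooth base change.  So (b) implies~(c), by
Theorem~\ref{thm:failure}.

Assume~(c).  We use a transfer argument, as in May--McClure~\cite{MM82}.
Let $C$ be the fiber of~$\gamma_G$, smashed with the cofibers of~$\eta$ and
of a finite set of generators of~$I(G)$.  Then $I(G)$ and $\eta$ act
nilpotently on~$C$, and we must show that $C = 0$.  Note that if $X_+$ is
dualizable and $X_+ \wedge E = 0$, then the Euler characteristic of~$X$ acts
by zero on~$E$.

Let $\ell$ divide~$|G|$, let $\Pi$ be a Sylow $\ell$-subgroup, and let $X =
G/\Pi \times \Spec k(\mu_\ell)$.  By Theorem~\ref{thm:A}, $X_+ \wedge C/\ell
= 0$.  Elements of rank zero in $K^{MW}_0(k)$ are multiples of~$\eta$.  So
the Euler characteristic of~$X$ is congruent modulo $(I(G),\eta)$ to $[G :
\Pi] \cdot [k(\mu_\ell) : k]$, which is prime to~$\ell$.  Hence $C/\ell =
0$.  Also $G_+ \wedge C = 0$, and $[G] \equiv |G|$ modulo~$I(G)$.  Thus
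$|G|$ acts both invertibly and nilpotently on~$C$, which proves~(a).

For the last assertion, by~\eqref{eq:tomDieck} it remains to see that
$F(BG_+, \bS^\wedge_\eta)$ is $I(G)$-complete.  It is a limit of spectra
$F((U/G)_+, \bS/\eta^n)$, with $U$ smooth and free.  An element $y \in I(G)$
gives an endomorphism of the unit in $SH(U/G)$.  At each point it has rank
zero, and so is a multiple of~$\eta$.  Thus $(\bS/\eta^n)[1/y]$ vanishes at
every point of~$U/G$, and is zero by localization and continuity.  By
compactness, $y$ acts nilpotently on $\bS/\eta^n$ in $SH(U/G)$.  So each
term of the limit is $I(G)$-complete.
\end{proof}

\section{The Lin and Gunawardena theorems over a general base}
\label{sec:Lin}

Let $L^{2n-1}$ be the complement of the zero section in $\sO(-\ell)$ over
$\bP^{n-1}$.  Let $L_{-2m}^\infty$ be the colimit over~$n$ of the Thom
spectra of $-m\sO(1)$ over $L^{2n-1}$, and let $L_{-\infty}^\infty = \lim_m
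L_{-2m}^\infty$.  This tower and the compatible maps $\bS \to \Sigma
L_{-2m}^\infty$ are constructed in \cite[\S10]{GR23}.  The construction uses
only Thom spectra and Atiyah duality for projective spaces, and so it
applies over~$\bZ$.  Pulling back to~$S$ and passing to the limit
defines~$e$.  There is a cofiber sequence
\begin{equation} \label{eq:Gysin}
L_{-2m}^\infty \longto Th(-m\sO(1) \downarrow \bP^\infty)
	\longto Th(\sO(-\ell) - m\sO(1) \downarrow \bP^\infty) \,,
\end{equation}
and $L_{-2m}^\infty$ has cells $S^{2j,j}$ and $S^{2j+1,j+1}$ for $j \ge -m$.

\begin{proposition} \label{prop:complete}
The spectrum $L_{-\infty}^\infty$ is $(\ell,\eta)$-complete.
\end{proposition}

\begin{proof}
Let $(E,N)$ be either $(\bS[1/\eta], \bS)$ or $(\bS[1/\ell], \bS/\eta)$.  It
suffices to show that $F(E, N \wedge L_{-\infty}^\infty)$ has trivial
homotopy groups in both cases, over every~$S$.  The first case then shows
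that $L_{-\infty}^\infty$ is $\eta$-complete, and the second that each
$L_{-\infty}^\infty/\eta^n$ is $\ell$-complete.

We claim that $E \wedge N \wedge L_{-2m}^\infty$ is a finite extension of
spectra $E \wedge S^{t,w}$ with $t-w \le 1-m$.

In the first case we argue as follows; compare Haution~\cite{Hau}.  A line
bundle and its inverse have equivalent Thom spectra over their base, since
the complements of their zero sections are isomorphic.  So the Thom spectrum
of a virtual bundle on $\bP^1_\bZ$ depends only on its rank and the parity
of its degree.  For odd degree it is a suspension of $Th(\sO(1)) \simeq
\bP^2 \simeq \Sigma^{2,1} \bS/\eta$.  By purity,
$$
Th(\xi \downarrow \bP^{j+1}) / Th(\xi \downarrow \bP^{j-1})
	\simeq Th(\xi + j\sO(1) \downarrow \bP^1) \,.
$$
Take all $j\ge0$ for which the degree on the right is odd.  We find that,
after inverting~$\eta$, each Thom spectrum over $\bP^\infty$
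in~\eqref{eq:Gysin} is zero or reduces to its bottom cell.

In the second case, the last map in~\eqref{eq:Gysin} acts on $MGL$-homology
as cap product with a power series $-\ell x + \cdots$ in the orientation
class.  So the bottom cell $S^{-2m,-m} \to L_{-2m}^\infty$ is an
$MGL[1/\ell]$-equivalence.  By Lemma~\ref{lem:convergence}, it becomes an
equivalence after smashing with $E \wedge N$.  This proves the claim.

By the claim and~(H1), every map $E \wedge N \wedge L_{-2m}^\infty \to E
\wedge N \wedge L_{-2m'}^\infty$ with $m > m'+d+1$ is null.  Since $DE
\simeq DE \wedge E$, the tower $\{DE \wedge N \wedge L_{-2m}^\infty\}_m$ is
pro-zero.  Finally,
$$
DE \wedge N \wedge L_{-2m}^\infty \longto F(E, N \wedge L_{-2m}^\infty)
$$
is a $\pi_{*,*}$-isomorphism.  Indeed, it is an equivalence for each finite
skeleton.  If the remaining cells have $t-w \ge j$, then by~(H1) and the
Milnor sequence their contributions to both sides vanish for $t-w < j-d-1$.
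Passing to the limit over~$m$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We may assume that $S$ is connected.  By the Thom isomorphism and~(H4), the
tower $\{L_{-2m}^\infty\}$ is admissible, and $\colim_m \bar
H^{*,*}(L_{-2m}^\infty)$ is $R_{\loc}$ for $r=1$, as in
\cite[Prop.~10.10]{GR23}.  The map~$e$ takes $\Sigma uv^{-1}$ to $1 \in
H^{0,0} = \bF_\ell$.  This can be checked over~$\mathbb{Q}$, where it is
\cite[Prop.~10.15]{GR23}.  By Theorem~\ref{thm:AGM} and
Proposition~\ref{prop:comparison}, $e$ is an $(\ell,\eta)$-equivalence.  Its
target is complete by Proposition~\ref{prop:complete}.
\end{proof}

\begin{remark}
Theorem~\ref{thm:C} shows that $e$ is an $\ell$-adic equivalence precisely
when $\bS^\wedge_\ell$ is $\eta$-complete.  This fails over $\mathbb{R}$ for
odd~$\ell$, where $\bS^\wedge_\ell$ has a nonzero summand on which $\eta$ is
invertible.  So the completion at~$\eta$ cannot be omitted from that
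theorem.
\end{remark}

\end{document}
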